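\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{Subgroup distortion and tameness beyond dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Subgroup Tameness Theorem to closed hyperbolic manifolds of every dimension, for finitely generated subgroups whose limit set lies in an Ahlfors $2$-regular set. Such a subgroup is either undistorted or a virtual fiber of a totally geodesic $3$-manifold. In a cubulated hyperbolic group, the same hypothesis forces the distortion to be linear or exponential, and all distortion comes from mapping tori. The proof replaces $3$-manifold topology by percolation, and it is new even in dimension three.
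\end{abstract}

\maketitle

\section{Introduction}

A finitely generated subgroup $H$ of a finitely generated group $G$ carries two natural metrics: its own word metric and the one it inherits from $G$. Gromov \cite{Gro93} proposed to compare them by the \emph{distortion} function
\[
\Delta_H^G(n)=\max\bigl\{\,|h|_H \bigm| h\in H,\ |h|_G\le n\,\bigr\}.
\]
When $G$ is hyperbolic, the distortion is linear exactly when $H$ is quasiconvex. Otherwise it can be very large. It can grow like any of Ackermann's functions \cite{BDR13}, or have no recursive bound \cite{Rip82}.

Fundamental groups of $3$-manifolds behave much better. Nguyen and Sun \cite{NS19} showed that their finitely generated subgroups have linear, quadratic, exponential or double exponential distortion, and that the distortion is carried by a surface assembled from pieces of fibers. For the hyperbolic pieces they rely on the Subgroup Tameness Theorem: a finitely generated subgroup of a finite volume hyperbolic $3$-manifold group is geometrically finite or a virtual fiber. This combines the tameness theorem of Agol \cite{Agol04} and Calegari--Gabai \cite{CG06} with Canary's covering theorem \cite{Can96}. The proofs depend on embedded surfaces in $3$-manifolds, and the conclusion fails in dimension four, where a finitely generated subgroup need not even be finitely presented \cite{BM94}. This leaves the following problem.

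\begin{prob}\label{prob}
What forces the distortion of a subgroup of a hyperbolic group to come from a fibration? Is the topology of $3$-manifolds needed, or is there a reason in coarse geometry?
\end{prob}

Earlier work suggests looking at the size of the limit set $\Lambda(H)$. In $\HH^3$, Bishop and Jones \cite{BJ97} proved that the limit set of a finitely generated geometrically infinite group has Hausdorff dimension two. In higher dimensions and in CAT($-1$) spaces there are geometric finiteness theorems for groups of critical exponent less than one \cite{LW26,Hou26}, a range in which no fibers occur. For mapping tori of free groups, Linton \cite{Lin25} obtained a structure theory of subgroups by algebraic methods.

We show that a metric condition of two-dimensionality on the limit set is enough. Recall that a compact metric space is \emph{Ahlfors $q$-regular} if it carries a measure for which balls of radius $r$ have mass comparable to $r^q$, for $r$ up to the diameter.

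\begin{thm}\label{manifold}
Let $M$ be a closed hyperbolic manifold of dimension $n\ge3$, and let $H<\pi_1(M)$ be a finitely generated subgroup whose limit set lies in an Ahlfors $2$-regular subset of $S^{n-1}$. Then exactly one of the following holds.
\begin{enumerate}
\item $H$ is quasiconvex, and its distortion is linear.
\item There is a totally geodesic immersion $N\looparrowright M$ of a closed hyperbolic $3$-manifold that fibers over the circle, such that the fiber group has finite index in $H$. The distortion of $H$ is exponential.
\end{enumerate}
\end{thm}

For $n=3$ the hypothesis always holds, and we recover the Subgroup Tameness Theorem for closed manifolds. For $n\ge4$ the $3$-manifold is part of the conclusion. The subgroups in (2) have round $2$-spheres as limit sets, so the theorem characterizes them among all finitely generated distorted subgroups. The exponent $2$ cannot be replaced by any larger number (Remark~\ref{sharp}).

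Theorem~\ref{manifold} follows from a result that involves no manifolds. We call a finitely generated group $E$ a \emph{semi-fiber} of a group $K$ if $K=\langle E,t\rangle$, where $tEt^{-1}\subset E$ and no nonzero power of $t$ lies in $E$. Thus $K$ is the mapping torus of an injective endomorphism of $E$. By a visual metric on $\partial G$ we mean one that comes from any geometric action of $G$ on a proper geodesic space.

\begin{thm}\label{general}
Let $G$ be a torsion-free non-elementary hyperbolic group that acts geometrically on a CAT(0) cube complex or on some $\HH^n$, and fix a visual metric on $\partial G$. Let $H<G$ be a finitely generated subgroup whose limit set lies in an Ahlfors $q$-regular subset of $\partial G$ with $q\le2$. Then exactly one of the following holds.
\begin{enumerate}
\item $H$ is quasiconvex, and $\Delta_H^G$ is linear.
\item $H$ contains a non-quasiconvex semi-fiber of a quasiconvex subgroup $K<G$ whose limit set has Hausdorff dimension $2$, and $\Delta^G_H$ is exponential.
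\end{enumerate}
If $\partial G$ has Hausdorff dimension at most $2$, then this applies to every finitely generated subgroup of $G$, and $K$ has finite index in $G$.
\end{thm}

The last statement covers cubulated groups that act geometrically on a CAT($-1$) space with volume entropy at most $2$. The borderline dimension is not confined to $3$-manifold groups. By Bourdon's formula \cite{Bou00}, it occurs for the right-angled hexagonal building whose edges lie alternately in $4$ and in $6$ chambers. The boundary of this building is a Menger curve.

In dimension three, tameness provides surfaces of bounded area that exit the ends of the convex core \cite{Can93}. Our main step is a coarse version of this. In Section~\ref{sec:core} we define the \emph{core graph} $\bar C_H$, a discrete model of the convex core of $H$. We also define the \emph{packing area} $\alpha(Z)$ of a set $Z\subset\partial G$, which is finite for the limit sets in Theorem~\ref{general}. For a set $W$ of vertices of a graph, $\partial W$ denotes the set of vertices outside $W$ that have a neighbor in $W$.

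\begin{thm}\label{technical}
Let $G$ and the visual metric be as in Theorem~\ref{general}. There is a constant $c$ with the following property. If $H<G$ is a nontrivial subgroup with $k$ generators and $\alpha(\Lambda(H))<\infty$, then every finite set of vertices of $\bar C_H$ lies in a finite set $W$ with
\[
|\partial W|\le c\,\alpha(\Lambda(H))\,k .
\]
\end{thm}

To prove Theorem~\ref{technical}, we cut the Cayley graph of $H$ along a sparse random family of hyperplanes. The resulting clusters behave like geometrically finite groups with $k$ generators. In particular, they satisfy an analogue of Ahlfors' finiteness theorem: the frontiers of their convex hulls have total size $O(k)$. As the hyperplanes become sparser, the hulls engulf any given part of the core, and the bound does not change. The sets $W$ are superlevel sets of the probability of being engulfed.

Several tools come from earlier work. Percolation by walls and hyperplanes is studied by Mukherjee and Recke \cite{MR23}. Counting dimensions by mass transport follows \cite{BLPS99,Gab05}. The passage from Lipschitz functions at infinity to $\ell^p$-cocycles is used in \cite{BP03,BMV05}. The step from bounded cuts to a fibration is modelled on the covering theorem of Thurston and Canary. We do not use the tameness theorem, the covering theorem or virtual specialness.

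Our hypothesis is stronger than asking that $\Lambda(H)$ have Hausdorff dimension at most $2$, and we have not been able to decide whether that weaker condition suffices. We also do not treat manifolds with cusps.

\subsection{Overview}
Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:core} introduces cores, packing area and frontiers. Theorem~\ref{technical} is proved in Section~\ref{sec:cuts}, and Theorems~\ref{general} and \ref{manifold} in Section~\ref{sec:distortion}.

\section{Preliminaries}\label{sec:prelim}

For non-decreasing functions we write $f\preceq g$ if $f(n)\le c\,g(cn+c)+cn+c$ for some $c$. We call $f$ \emph{exponential} if $e^n\preceq f\preceq e^n$.

Throughout the paper, $G$ is as in Theorem~\ref{general}, and $X$ is the proper geodesic space with a geometric $G$-action that defines the visual metric $\rho$. Fix $o\in X$, put $V=Go$, and choose $D$ so that every point of $X$ is within $D$ of $V$. The action on $V$ is free, and balls of a given radius contain boundedly many points of $V$.

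The Gromov product is $(p|q)_x=\frac12\bigl(d(x,p)+d(x,q)-d(p,q)\bigr)$, extended to $X\cup\partial X$ as usual. It is $1$-Lipschitz in $x$. For points of $X$ it satisfies
\begin{equation}\label{basechange}
(p|q)_y=(p|q)_x+d(x,y)-(p|y)_x-(q|y)_x ,
\end{equation}
and this holds up to a bounded error for $p,q\in\partial X$. Choose $\delta\ge1$ so that for all $x,y\in X$, all $p,q,r\in X\cup\partial X$ and every geodesic $[p,q]$,
\begin{gather}
(p|q)_x\ge\min\{(p|r)_x,(r|q)_x\}-\delta,\tag{H1}\\
\bigl|(p|q)_x-d(x,[p,q])\bigr|\le\delta,\tag{H2}\\
(p|y)_x+(p|x)_y\ge d(x,y)-\delta.\tag{H3}
\end{gather}
We rescale $X$ so that $\rho(\xi,\eta)$ is comparable to $e^{-(\xi|\eta)_o}$. For $X=\HH^n$ the round metric already has this form.

The notation $A\lesssim B$ means $A\le cB$, where $c$ depends only on $G$, $X$, $o$ and $\rho$. In particular $c$ does not depend on any subgroup.

The \emph{Ahlfors regular conformal dimension} of a compact metric space is the infimum of the $q$ for which it is quasisymmetric to an Ahlfors $q$-regular space. We quote three results about it and about limit sets.

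\begin{thm}\label{quoted}
Let $K<G$ be a non-elementary quasiconvex subgroup, and let $q$ be the Hausdorff dimension of $\Lambda(K)$.
\begin{enumerate}
\item \textup{(Coornaert \cite{Coo93})} $\Lambda(K)$ is Ahlfors $q$-regular, and the number of $g\in K$ with $d(o,go)\le n$ is comparable to $e^{qn}$.
\item \textup{(Bourdon--Pajot \cite{BP03})} The first $\ell^p$-cohomology of $K$ is nonzero for every $p$ greater than the Ahlfors regular conformal dimension of $\Lambda(K)$. In particular, if the $\ell^2$-Betti number $b_1^{(2)}(K)$ vanishes, then this dimension is at least $2$.
\item \textup{(Bonk--Kleiner \cite[Theorem 1.4]{BK05})} Suppose that $X=\HH^n$, that $q>1$, and that $q$ is also the Ahlfors regular conformal dimension of $\Lambda(K)$. Then $q$ is an integer, and $K$ acts cocompactly on a totally geodesic copy of $\HH^{q+1}$.
\end{enumerate}
\end{thm}

The next lemma is well known. We include the proof because we need the bound at all scales.

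\begin{lem}\label{lower}
If $H<G$ is finitely generated and not quasiconvex, then $e^n\preceq\Delta_H^G$.
\end{lem}

\begin{proof}
Let $m(h)$ be the largest distance from a point of $[o,ho]$ to $Ho$. This function is unbounded, and it changes by at most a constant $c$ when $h$ is multiplied on the right by a generator. So for each $n$ there is an $h$ with $n\le m(h)\le n+c$. Let $x\in[o,ho]$ realize $m(h)$. Move from $x$ in both directions along $[o,ho]$ for a distance $2m(h)$, or until an endpoint is reached, and call the resulting points $p$ and $q$. Let $a,b\in Ho$ be closest to $p,q$.

Then $d(a,b)\le6m(h)$, and $[a,p]$ and $[q,b]$ stay at distance at least $n$ from $x$. Quadrilaterals are thin, so for large $n$ the geodesic $[a,b]$ passes boundedly close to $x$. A word in the generators of $H$ leading from $a$ to $b$ traces a path that stays at distance $n-O(1)$ from $x$. By \cite[III.H.1.6]{BH99} its length is at least exponential in $n$.
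\end{proof}

\section{The core of a subgroup and the frontier of a subset}\label{sec:core}

Put $r_0=D+\delta$ and $r_1=r_0+2\delta$. In this section $Z$ is a subset of $\partial X$ with at least two points. Let
\[
C(Z)=\{x\in V\mid(\xi|\eta)_x\le r_0\text{ for some }\xi,\eta\in Z\}.
\]
By (H2), the set $C(Z)$ is within uniformly bounded Hausdorff distance of the union of the geodesics with both ends in $Z$. So it is quasiconvex, uniformly in $Z$. We make each subset of $V$ into a graph by joining distinct points at distance at most $\ell$. We fix $\ell$ so large that the following hold for every $Z$.
\begin{enumerate}
\item[(C1)] Any $x,y\in C(Z)$ are joined in $C(Z)$ by an edge path with at most $d(x,y)+1$ edges whose vertices lie within $\ell$ of $[x,y]$.
\item[(C2)] $C(Z)$ becomes simply connected when its triangles are filled in.
\end{enumerate}
Property (C1) follows from quasiconvexity. Property (C2) is Rips' theorem \cite[III.$\Gamma$.3.23]{BH99}, whose proof only needs a vertex near each point of a geodesic between vertices.

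\begin{defn}
The \emph{core graph} of a nontrivial subgroup $H<G$ is $\bar C_H=H\backslash C(\Lambda(H))$.
\end{defn}

The core graph is connected and has bounded degree. It is finite if and only if $H$ is quasiconvex.

For a finite set in the unit square, the squares of the distances to nearest neighbors have bounded sum. The following definition asks for this from every viewpoint in $X$.

\begin{defn}
The \emph{packing area} of $Z$ is
\[
\alpha(Z)=\sup_{z,F}\ \sum_{\xi\in F}\ \min_{\eta\in F-\{\xi\}}e^{-2(\xi|\eta)_z},
\]
where $z$ ranges over $X$, and $F$ over finite subsets of $Z$ with $|F|\ge2$.
\end{defn}

The packing area is monotone and $G$-invariant, and $\alpha(Z)\gtrsim1$. If $Z$ is the closure of an increasing union of sets $Z_m$, then approximating $F$ and using (H1) gives
\begin{equation}\label{union}
\alpha(Z)\le e^{4\delta}\sup_m\alpha(Z_m).
\end{equation}

\begin{lem}\label{regular}
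If $Z$ lies in an Ahlfors $q$-regular subset of $\partial X$ with $q\le2$, then $\alpha(Z)<\infty$.
\end{lem}

\begin{proof}
Consider a finite subset of $Z$ with at least two points and diameter $R$, and let $r_\xi$ be the $\rho$-distance from a point $\xi$ to its nearest neighbor. The open balls of radius $r_\xi/2$ about the points $\xi$ are disjoint and lie in a ball of radius $2R$. So $\sum r_\xi^q\le c_ZR^q$ for a constant $c_Z$. Since $r_\xi\le R$, it follows that $\sum r_\xi^2\le c_ZR^2$.

Now fix $z$ and $F$, and put $s=d(o,z)$. For integers $0\le j\le s$, let $F_j$ be the set of $\xi\in F$ with $j\le(\xi|z)_o<j+1$. For $\xi\in F_j$ and $\eta\in F_i$ with $i\le j$, (H1) and \eqref{basechange} give
\[
\rho(\xi,\eta)\lesssim e^{-i},\qquad e^{-(\xi|\eta)_z}\lesssim\rho(\xi,\eta)\,e^{i+j-s}.
\]
If $|F_j|\ge2$, we take nearest neighbors within $F_j$ and find that $F_j$ contributes $\lesssim c_Ze^{2(j-s)}$ to the sum defining $\alpha$. If $|F_j|=1$ and some $F_i$ with $i<j$ is nonempty, then $F_j$ contributes $\lesssim e^{2(j-s)}$. At most one point of $F$ remains, and it contributes at most $1$. Summing over $j\le s$ proves the lemma.
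\end{proof}

For a nonempty set $A\subset X$, put
\[
h_A(x)=\inf_{a,b\in A}(a|b)_x .
\]
This function is $1$-Lipschitz, and it is roughly the distance from $x$ to the convex hull of $A$.

\begin{defn}
For $r\ge r_1$, the \emph{frontier} of $A$ in $C(Z)$ at distance $r$ is
\[
S_r(A,Z)=\{x\in C(Z)\mid r<h_A(x)\le r+\ell\}.
\]
\end{defn}

The packing area enters our arguments only through the next lemma.

\begin{lem}\label{frontier}
For every nonempty $A\subset X$, every $r\ge r_1$ and every $z\in X$,
\[
\sum_{x\in S_r(A,Z)}e^{-2d(z,x)}\lesssim\alpha(Z).
\]
\end{lem}

\begin{proof}
Write $S=S_r(A,Z)$ and fix $a_0\in A$. For $x\in S$, the definition of $C(Z)$ and (H1) give a point $\xi_x\in Z$ with $(\xi_x|a_0)_x\le r_0+\delta$. Since $(a|a_0)_x>r_0+2\delta$ for all $a\in A$, (H1) gives
\[
(\xi_x|a)_x\le r_0+2\delta\qquad\text{for all }a\in A .
\]

Let $x,y\in S$ with $d(x,y)\ge R:=\ell+2r_0+9\delta$. We claim that $(\xi_x|y)_x\le r_0+3\delta$. Otherwise (H1) would give $(a|y)_x\le r_0+3\delta$ for all $a\in A$. Then \eqref{basechange} would give
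\[
h_A(y)\ge h_A(x)+R-2r_0-6\delta>r+\ell,
\]
contradicting $y\in S$. By symmetry $(\xi_y|x)_y\le r_0+3\delta$, so $(\xi_y|y)_x>r_0+4\delta$ by (H3). Now the claim and (H1) give $(\xi_x|\xi_y)_x\le r_0+4\delta$. Hence
\[
(\xi_x|\xi_y)_z\le d(z,x)+r_0+4\delta .
\]

If $S'\subset S$ is finite and $R$-separated, with at least two points, we take $F=\{\xi_x\mid x\in S'\}$ and obtain $\sum_{x\in S'}e^{-2d(z,x)}\lesssim\alpha(Z)$. This bound is trivial for a single point. Finally, $V$ is a union of boundedly many $R$-separated sets.
\end{proof}

\begin{cor}\label{growth}
Suppose that $\alpha(Z)<\infty$ and that a subgroup $K<G$ preserves $Z$.
\begin{enumerate}
\item The number of $g\in K$ with $d(o,go)\le n$ is $O(e^{2n})$.
\item If $Z\not\subset\Lambda(K)$, then $\sum_{g\in K}e^{-2d(o,go)}<\infty$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Take $A=\{o\}$ and $z=o$ in Lemma~\ref{frontier}. This shows that $C(Z)$ has $O(e^{2n})$ points within distance $n$ of $o$, and $C(Z)$ contains an orbit of $K$.

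(2) Take $A=Ko$, and let $x_j\in C(Z)$ converge to a point $\xi\in Z-\Lambda(K)$. If $h_A(x_j)$ were bounded, then (H1) would give $a_j\in A$ with $(a_j|o)_{x_j}$ bounded, and $a_j$ would converge to $\xi$. So $h_A$ is unbounded on $C(Z)$, and $S_r(A,Z)$ is nonempty for some $r\ge r_1$. This set is $K$-invariant, and we apply Lemma~\ref{frontier} to it.
\end{proof}

\section{The core of a finitely generated subgroup has bounded cuts}\label{sec:cuts}

In this section we prove Theorem~\ref{technical}. We fix a nontrivial subgroup $H=\langle s_1,\dots,s_k\rangle$ with $\alpha:=\alpha(\Lambda(H))<\infty$. We write $C=C(\Lambda(H))$ and $S(A)=S_{r_1}(A,\Lambda(H))$.

\subsection{Some preparation}\label{prep}

\noindent\textbf{Preparation Step I: Random walls.}
Let $X'$ be either $\HH^n$ or the vertex set of a CAT(0) cube complex with its combinatorial metric, with a geometric action of $G$. Let $f\colon V\to X'$ be an equivariant map. It is a quasi-isometry.

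The hyperplanes of $X'$ carry a $G$-invariant measure $\nu$, namely Crofton's measure or the counting measure, for which the hyperplanes separating $p$ from $q$ have measure $d(p,q)$. The hyperplanes that separate two points of a ball of radius $r$ have measure bounded in terms of $r$. Half-spaces are convex.

For $\varepsilon>0$, choose hyperplanes by a Poisson process of intensity $\varepsilon\nu$. The law of this process is $G$-invariant. Call two points of $V$ equivalent if no chosen hyperplane separates their images under $f$, and call the equivalence classes \emph{cells}.

\begin{lem}\label{cells}
\begin{enumerate}
\item The probability that two given points of $V$ lie in the same cell tends to $1$ as $\varepsilon\to0$.
\item For each $\varepsilon$ there are $c_1,c_2>0$ with the following property. For $x,y\in V$, the probability that some cell $A$ has $h_A(x)\le r_1$ and $h_A(y)\le r_1$ is at most $c_1e^{-c_2d(x,y)}$.
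\end{enumerate}
\end{lem}

\begin{proof}
For points $x,y$, the probability in (1) is $e^{-\varepsilon d(fx,fy)}$.

Suppose that $A$ is as in (2). By (H2) and the stability of quasi-geodesics, there is a constant $r'$ such that the $r'$-balls about $fx$ and $fy$ both meet geodesics of $X'$ with endpoints in $f(A)$. Half-spaces are convex, so no chosen hyperplane separates these two balls. The hyperplanes that separate them have measure at least $d(fx,fy)-O(1)$.
\end{proof}

\noindent\textbf{Preparation Step II: Clusters.}
We regard the Cayley graph of $H$ as a graph with vertex set $Ho$ and edge set $\cE=H\times\{1,\dots,k\}$, where the edge $e=(h,i)$ runs from $e^-=ho$ to $e^+=hs_io$. Thus $H$ acts freely on $\cE$ with $k$ orbits. For a function $\psi$ on $X$, put $d\psi(e)=\psi(e^+)-\psi(e^-)$.

Call an edge of $\cE$ \emph{open} if its endpoints lie in the same cell. A \emph{cluster} is the vertex set of a component of the graph on $Ho$ formed by the open edges. Each cluster lies in a cell.

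Almost surely, every cluster $A$ satisfies
\begin{equation}\label{summable}
\sum_{a\in A}e^{-2d(x,a)}<\infty\qquad\text{for all }x\in X .
\end{equation}
Indeed, by Lemma~\ref{cells}(2) the expectation of this sum, for $x=o$ and the cluster of $o$, is at most $\sum_{h\in H}c_1e^{-(2+c_2)d(o,ho)}$. This is finite by Corollary~\ref{growth}(1). The other clusters are handled by invariance.

\subsection{Two lemmas on test functions}

The first lemma attaches a function and a measure to a path that looks large from a point $x$. The second says that such a measure pairs weakly with the functions attached to other points.

\begin{lem}\label{test}
For every $\lambda>0$ there is an $L$ with the following property. Let $x\in V$, and let $a_0,\dots,a_m\in X$ satisfy
\[
d(a_{i-1},a_i)\le\lambda,\qquad d(x,a_i)\ge L,\qquad(a_0|a_m)_x\le r_1+\ell+1 .
\]
Then there are a function $\psi\colon X\to\R$ and a signed measure $\theta$ on $\{a_0,\dots,a_m\}$ such that
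\begin{enumerate}
\item[(a)] $|\psi(p)-\psi(q)|\lesssim e^{-(p|q)_x}$ for all $p,q\in X$;
\item[(b)] $\theta$ has total mass zero, and $\iint\bigl(1+(p|q)_x\bigr)\,d|\theta|(p)\,d|\theta|(q)\lesssim1$;
\item[(c)] $\int\psi\,d\theta=1$.
\end{enumerate}
The implied constants do not depend on $\lambda$.
\end{lem}

\begin{proof}
We may assume that $x=o$. By cocompactness, each $p\in X$ is boundedly close to a bi-infinite geodesic. By (H1) and (H3), one of its ends $\hat p$ satisfies $(p|\hat p)_o\ge d(o,p)-O(1)$. Then (H1) gives $(\hat p|\hat q)_o\ge(p|q)_o-O(1)$. So the function
\[
\psi(p)=\rho(\hat a_0,\hat p)
\]
satisfies (a).

For large $L$, (H1) also gives $(\hat a_0|\hat a_m)_o\le(a_0|a_m)_o+2\delta$. Thus $\psi(a_0)=0$ and $\psi(a_m)\ge4c_0$, where $c_0>0$ does not depend on $\lambda$. By (a) we have $|\psi(a_i)-\psi(a_{i-1})|\lesssim e^{\lambda-d(o,a_i)}$. So we can enlarge $L$ to get
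\[
|\psi(a_i)-\psi(a_{i-1})|\le e^{-d(o,a_i)/2}\le c_0 .
\]
For $0<\tau\le4c_0$, let $p(\tau)$ be the first $a_i$ with $\psi(a_i)\ge\tau$. Then
\begin{equation}\label{overshoot}
\tau\le\psi(p(\tau))\le\tau+e^{-d(o,p(\tau))/2}.
\end{equation}
Let $\theta_0$ be the image under $\tau\mapsto p(\tau)$ of Lebesgue measure on $[3c_0,4c_0]$ minus Lebesgue measure on $(0,c_0]$. It has total mass zero, and $\int\psi\,d\theta_0\ge2c_0^2$. Let $\theta$ be the multiple of $\theta_0$ that satisfies (c).

To check (b), fix $q\in X$ and $t\ge0$, and consider the parameters $\tau$ with $(p(\tau)|q)_o\ge t$. By (H1) and (a), the corresponding values $\psi(p(\tau))$ differ from each other by $\lesssim e^{-t}$. Also $d(o,p(\tau))\ge t$. By \eqref{overshoot}, these parameters lie in an interval of length $\lesssim e^{-t/2}$. So
\[
|\theta|\{p\mid(p|q)_o\ge t\}\lesssim e^{-t/2},
\]
and integrating in $t$ and $q$ gives (b).
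\end{proof}

\begin{lem}\label{pairing}
Let $S\subset V$ satisfy $\sum_{y\in S}e^{-2d(z,y)}\le\beta$ for all $z\in X$. For each $y\in S$, let $\psi_y$ satisfy \textup{(a)} with base point $y$. Let $\theta$ be a finitely supported measure satisfying \textup{(b)} with some base point $x$. Then
\[
\sum_{y\in S}\Bigl(\int\psi_y\,d\theta\Bigr)^2\lesssim\beta .
\]
\end{lem}

\begin{proof}
Let $p,q\in X$. By (H2), $e^{-(p|q)_y}\lesssim\max_we^{-d(y,w)}$, where $w$ ranges over the points of $[p,q]$ at integer distance from $p$. Hence
\begin{equation}\label{cross}
\begin{split}
\sum_{y\in S}e^{-d(y,p)-d(y,q)}&=e^{-d(p,q)}\sum_{y\in S}e^{-2(p|q)_y}\\
&\lesssim\beta\,(1+d(p,q))\,e^{-d(p,q)}\lesssim\beta\,e^{-d(p,q)/2}.
\end{split}
\end{equation}
Let $p_i$ denote the point of $[x,p]$ at integer distance $i$ from $x$. Since $\theta$ has total mass zero,
\[
\Bigl|\int\psi_y\,d\theta\Bigr|\le\int|\psi_y(p)-\psi_y(x)|\,d|\theta|(p)\lesssim\int\sum_ie^{-d(y,p_i)}\,d|\theta|(p).
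\]
We square this, sum over $y$, and apply \eqref{cross}:
\[
\sum_{y\in S}\Bigl(\int\psi_y\,d\theta\Bigr)^2\lesssim\beta\iint\sum_{i,j}e^{-d(p_i,q_j)/2}\,d|\theta|(p)\,d|\theta|(q).
\]
Put $s=(p|q)_x$. The triangle inequality gives $d(p_i,q_j)\ge|i-j|$ and $d(p_i,q_j)\ge i+j-2s$. By the first bound, the terms with $\min\{i,j\}\le s$ contribute $\lesssim1+s$ to the inner sum. By the second, the other terms contribute $\lesssim1$. Now apply (b).
\end{proof}

\subsection{The size of the frontiers is bounded by the rank}

If many vectors are nearly independent, then they cannot lie in a space of small dimension. We need the following equivariant form of this principle. It assumes no bound on the norms of the vectors.

\begin{lem}\label{dimension}
Let $I\subset C$ be a random set, and let $v_x,w_x\in\ell^2(\cE)$, for $x\in I$, be random vectors, with $H$-invariant joint law. Suppose that almost surely, for all $x\in I$,
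\[
\langle v_x,w_x\rangle=1\qquad\text{and}\qquad\sum_{y\in I}\langle v_y,w_x\rangle^2\le B .
\]
Then $\sum_{x\in H\backslash C}\PP(x\in I)\le Bk$.
\end{lem}

\begin{proof}
Put $v_y=0$ for $y\notin I$, and fix $\eta>0$. Let $\mathbf 1_e$ and $\mathbf 1_y$ be the standard basis vectors of $\ell^2(\cE)\oplus\ell^2(C)$. Let $\mathcal L$ be the orthogonal complement of the vectors $v_y-\eta\mathbf 1_y$, for $y\in C$. It consists of the square summable vectors of the form
\[
\eta\varphi+\sum_{y\in C}\langle v_y,\varphi\rangle\mathbf 1_y,\qquad\varphi\in\ell^2(\cE).
\]
Let $P$ be the orthogonal projection onto $\mathcal L$. Testing against the vector given by $\varphi=w_x$, we find that
\[
\|P\mathbf 1_x\|^2\ge\frac1{\eta^2\|w_x\|^2+B}\qquad\text{for }x\in I .
\]

The coordinate projection $\mathrm{pr}$ onto $\ell^2(\cE)$ is injective on $\mathcal L$. So the partial isometry $U$ in the polar decomposition of $\mathrm{pr}\circ P$ satisfies $U^*U=P$. It depends measurably and equivariantly on the data, so the function $m(x,e)=\EE\,\langle U\mathbf 1_x,\mathbf 1_e\rangle^2$ on $C\times\cE$ is $H$-invariant. The actions on $C$ and $\cE$ are free, so we can sum $m$ over $H\backslash(C\times\cE)$ in two ways:
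\[
\sum_{x\in H\backslash C}\EE\,\|P\mathbf 1_x\|^2=\sum_{x\in H\backslash C}\sum_{e\in\cE}m(x,e)=\sum_{e\in H\backslash\cE}\sum_{x\in C}m(x,e)\le k .
\]
The last inequality holds because $\|U^*\mathbf 1_e\|\le1$. Now let $\eta\to0$ and apply monotone convergence to the lower bound for $\|P\mathbf 1_x\|^2$.
\end{proof}

Let $L$ be given by Lemma~\ref{test} for $\lambda=\max_id(o,s_io)$. We call a vertex $x\in C$ \emph{deep} if $d(x,Ho)\ge L$. Modulo $H$, all but finitely many vertices are deep. From now on, $I$ is the random set of deep vertices that lie in $S(A)$ for some cluster $A$.

\begin{prop}\label{ahlfors}
For every $\varepsilon>0$,
\[
\sum_{x\in H\backslash C}\PP(x\in I)\lesssim\alpha k ,
\]
where the implied constant does not depend on $\varepsilon$.
\end{prop}

\begin{proof}
For $x\in I$, choose a cluster $A_x$ with $x\in S(A_x)$, and a path of open edges $a_0,\dots,a_m$ in $A_x$ with $(a_0|a_m)_x\le r_1+\ell+1$. Let $\psi_x$ and $\theta_x$ be given by Lemma~\ref{test}. These choices can be made measurably and equivariantly. For one vertex in each orbit we take the first suitable path in a fixed enumeration of all finite paths, and we translate this rule.

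Let $v_x$ be equal to $d\psi_x$ on the open edges of $A_x$, and zero on all other edges. By (a), $|v_x(e)|\lesssim e^{\lambda-d(x,e^-)}$. So $v_x\in\ell^2(\cE)$ by \eqref{summable}. Since $\theta_x$ has total mass zero, there is a function $w_x$, supported on the edges of the chosen path, with $\langle d\psi,w_x\rangle=\int\psi\,d\theta_x$ for every function $\psi$. Therefore
\[
\langle v_y,w_x\rangle=\begin{cases}\int\psi_y\,d\theta_x&\text{if }A_y=A_x,\\ 0&\text{otherwise.}\end{cases}
\]
In particular $\langle v_x,w_x\rangle=1$. The points $y$ with $A_y=A_x$ lie in $S(A_x)$. So Lemmas~\ref{frontier} and \ref{pairing} give $\sum_y\langle v_y,w_x\rangle^2\lesssim\alpha$, and Lemma~\ref{dimension} applies.
\end{proof}

\subsection{Construction of the cuts}

\begin{proof}[Proof of Theorem~\ref{technical}]
For $x\in C$, put
\[
u(x)=\PP\bigl(h_A(x)\le r_1\text{ for some cluster }A\bigr).
\]
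This is an $H$-invariant function, and we regard it as a function on $\bar C_H$.

\smallskip\noindent\textbf{Step I:} \emph{For each $x$, $u(x)\to1$ as $\varepsilon\to0$.}
There are $\xi,\eta\in\Lambda(H)$ with $(\xi|\eta)_x\le r_0$. By (H1), points $a,b\in Ho$ close enough to $\xi,\eta$ satisfy $(a|b)_x\le r_1$. Join them by a path in the Cayley graph. By Lemma~\ref{cells}(1), this path is open with probability tending to $1$.

We now fix $\varepsilon$ so small that $u>3/4$ on the given finite set and on the finitely many vertices of $\bar C_H$ that are not deep.

\smallskip\noindent\textbf{Step II:} \emph{The set $\{u>1/4\}$ is finite in $\bar C_H$.}
Choose $R$ with $c_1e^{-c_2R}\le1/8$ in Lemma~\ref{cells}(2). Each $x\in C$ is close to a geodesic with both ends in $\Lambda(H)$. So there is a path $\gamma_x$ in $C$ from $x$ to a vertex $x'$ with $d(x,x')\ge R$, whose length is bounded independently of $x$.

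Suppose that a cluster $A$ has $h_A(x)\le r_1$. If also $h_A(x')\le r_1$, then the cell containing $A$ is as in Lemma~\ref{cells}(2). Otherwise, the first vertex of $\gamma_x$ at which $h_A>r_1$ lies in $S(A)$. For all but finitely many $x$ modulo $H$, every vertex of $\gamma_x$ is deep, and then
\[
u(x)\le\frac18+\sum_{y\in\gamma_x}\PP(y\in I).
\]
By Proposition~\ref{ahlfors}, $\PP(y\in I)\to0$ as $y$ leaves every finite subset of $\bar C_H$. This proves Step II.

\smallskip\noindent\textbf{Step III:} \emph{Some superlevel set has small boundary.}
For $1/4\le t\le3/4$, the set $W_t=\{u>t\}\subset\bar C_H$ is finite and contains the given set. Every vertex of $\partial W_t$ is deep.

Let $y\in C$ be deep, and let $x$ be a neighbor of $y$. If $h_A(x)\le r_1<h_A(y)$, then $y\in S(A)$. Hence $u(x)-u(y)\le\PP(y\in I)$. The image of $y$ lies in $\partial W_t$ only if $u(y)\le t<u(x)$ for some neighbor $x$, and the set of such $t$ has length at most $\PP(y\in I)$. So
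\[
\int_{1/4}^{3/4}|\partial W_t|\,dt\le\sum_{y\in H\backslash C}\PP(y\in I)\lesssim\alpha k ,
\]
and some $W_t$ satisfies the required bound.
\end{proof}

\section{Distortion of finitely generated subgroups}\label{sec:distortion}

We use Theorem~\ref{technical} twice. First we apply it to mapping tori, to show that they are quasiconvex. Then we apply it to $H$, to show that each end of its core is periodic.

\subsection{Mapping tori}

Let $E$ be a semi-fiber of $K=\langle E,t\rangle$, and put $E_\infty=\bigcup_{m\ge0}t^{-m}Et^m$. Then $K=E_\infty\rtimes\langle t\rangle$.

\begin{lem}\label{torus}
Let $E$ be a nontrivial semi-fiber of a subgroup $K<G$, and suppose that $\alpha(\Lambda(E))<\infty$. Then $K$ is non-elementary and quasiconvex. The Hausdorff dimension and the Ahlfors regular conformal dimension of $\Lambda(K)$ are both $2$.
\end{lem}

\begin{proof}
The group $K$ is not cyclic, so it is non-elementary. The closure of the increasing union $\bigcup_mt^{-m}\Lambda(E)$ is a nonempty closed $K$-invariant subset of $\Lambda(K)$, so it equals $\Lambda(K)$. By \eqref{union}, $\alpha(\Lambda(K))<\infty$.

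The subgroup $K_m=\langle E,t^m\rangle=E_\infty\rtimes\langle t^m\rangle$ has index $m$ in $K$. Its number of generators is bounded independently of $m$, and its limit set is $\Lambda(K)$. So the bound in Theorem~\ref{technical} for $K_m$ does not depend on $m$.

Suppose that $\bar C_K$ is infinite. Then it contains an embedded ray, which lifts to $m$ disjoint rays in the $m$-fold cover $\bar C_{K_m}$. A finite set $W$ containing their initial vertices has $|\partial W|\ge m$. For large $m$ this contradicts Theorem~\ref{technical}. So $K$ is quasiconvex.

The first $\ell^2$-Betti number is at most the number of generators, and it is multiplicative in the index \cite{Luc02}. So $b_1^{(2)}(K)=b_1^{(2)}(K_m)/m$ vanishes. By Theorem~\ref{quoted}(2), the conformal dimension is at least $2$. By Theorem~\ref{quoted}(1) it is at most the Hausdorff dimension, which is at most $2$ by Corollary~\ref{growth}(1).
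\end{proof}

\subsection{The ends of the core}

In this subsection $H<G$ is finitely generated and not quasiconvex, with $\alpha(\Lambda(H))<\infty$, and $C=C(\Lambda(H))$. Let $b$ be the bound given by Theorem~\ref{technical}.

There are connected $H$-invariant sets $W_1,W_2,\ldots\subset C$, finite modulo $H$, such that
\[
|H\backslash\partial W_i|\le b\qquad\text{and}\qquad W_i\cup\partial W_i\subset W_{i+1}.
\]
Indeed, since $H$ is finitely generated, $C$ contains a nonempty connected invariant set $W_0$ that is finite modulo $H$. Given $W_i$, we apply Theorem~\ref{technical} to the image of $W_i\cup\partial W_i$. We let $W_{i+1}$ be the component containing $W_i$ of the preimage of the resulting set. The sets $W_i$ exhaust $C$.

The complement of $H\backslash W_i$ in $\bar C_H$ has at most $b$ components. So $\bar C_H$ has finitely many ends, and it has at least one. After discarding finitely many $W_i$, we may assume that every infinite component of each of these complements is one-ended.

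Fix an end of $\bar C_H$. Choose nested components $O_1\supset O_2\supset\cdots$ of the sets $C-W_i$ that project to neighborhoods of this end. Let $E_i$ be the stabilizer of $O_i$ in $H$, and put $N_i=O_i\cap\partial W_i$. Then $E_{i+1}\subset E_i$, and $E_i\backslash O_i$ is a one-ended graph. Every path in $C$ that leaves $O_i$ passes through $N_i$.

\begin{lem}\label{neck}
For each $i$, write $(O,N,E)=(O_i,N_i,E_i)$.
\begin{enumerate}
\item $N$ is connected, and $E$ acts on it with at most $b$ orbits. In particular $E$ is finitely generated.
\item $E$ is not quasiconvex, and $O$ lies in a bounded neighborhood of $C(\Lambda(E))$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Distinct $H$-translates of $O$ are disjoint, which gives the bound on the orbits. Suppose that $N=N'\sqcup N''$, with both parts nonempty and no edge between them. Each triangle of $C$ then contains an even number of edges from $N'$ to $C-O$. So these edges define a cocycle modulo $2$. Both $O$ and $C-O$ are connected, so some loop enters $O$ once through $N'$ and leaves it once through $N''$. The cocycle is nonzero on this loop, which contradicts (C2).

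(2) Let $x\in O$. The set $W_i$ accumulates on all of $\Lambda(H)$, so there are $p,q\in W_i$ with $(p|q)_x\le r_1$. The paths given by (C1) from $x$ to $p$ and to $q$ meet $N$, at points $p'$ and $q'$. They lie within $\ell$ of $[x,p]$ and $[x,q]$, so $(p'|q')_x\le r_1+2\ell$.

By (1), it follows that $O$ lies in a bounded neighborhood of the union of the geodesics with endpoints in $Eo$. Since $E\backslash O$ is infinite, $E$ is not quasiconvex. In particular it is nontrivial. The orbit $Eo$ lies in a bounded neighborhood of the quasiconvex set $C(\Lambda(E))$, and hence so does $O$.
\end{proof}

\begin{prop}\label{periodic}
There are an index $i$, an element $t\in G$ and a vertex $x_0$ such that $E_i$ is a semi-fiber of $\langle E_i,t\rangle$ and $t^mx_0\in O_i$ for all $m\ge0$.
\end{prop}

\begin{proof}
Put $O_i^*=(O_i-N_i)\cap C(\Lambda(E_i))$. These sets decrease with $i$, and their intersection is empty. Each of them is nonempty. To see this, take $x\in O_i$ very far from $N_i$. By Lemma~\ref{neck}(2), there is a vertex $x'\in C(\Lambda(E_i))\subset C$ at bounded distance from $x$. The path from $x$ to $x'$ given by (C1) misses $N_i$, so $x'\in O_i^*$.

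We claim that the triples $(N_i,E_i,O_i^*)$ fall into finitely many classes under the action of $G$. By Lemma~\ref{neck}(1), $N_i=E_iT$ for a connected set $T$ of at most $b$ vertices, one from each orbit. The group $E_i$ is generated by the elements $g$ for which $gT$ is adjacent to $T$. After translating so that $o\in T$, there are finitely many possibilities for $T$ and for these generators, and hence for $(N_i,E_i)$. Next, $O_i^*$ is an $E_i$-invariant union of components of $C(\Lambda(E_i))-N_i$. There are only finitely many $E_i$-orbits of such components, because $C(\Lambda(E_i))$ is connected and locally finite and $E_i\backslash N_i$ is finite. This proves the claim.

So infinitely many of the triples are translates of each other. Among them we can choose $i<j$ with $O_j^*\ne O_i^*$. This gives $t\in G$ with
\[
tE_it^{-1}=E_j\subset E_i\qquad\text{and}\qquad tO_i^*=O_j^*\subsetneq O_i^* .
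\]
Then $t^mO_i^*\subsetneq O_i^*$ for all $m\ge1$, whereas $E_i$ preserves $O_i^*$. So no nonzero power of $t$ lies in $E_i$. Any $x_0\in O_i^*$ has the required property.
\end{proof}

\begin{prop}\label{retract}
Let $i$ be as in Proposition~\ref{periodic}. There is a $\mu>1$ with the following property. If two vertices of $N_i$ are joined by a path of length $n$ in $O_i$, then they are joined by a path of length at most $\mu^{n+1}$ in $N_i$.
\end{prop}

\begin{proof}
We drop the index $i$ and put $K=\langle E,t\rangle$. Since $\Lambda(E)\subset\Lambda(H)$, Lemma~\ref{torus} shows that $K$ is quasiconvex. By Lemma~\ref{neck}(2), $O$ lies in a bounded neighborhood of $C(\Lambda(K))$, and hence of $Ko$. Choose an $E$-equivariant map $\pi\colon O\to K$ with $d(x,\pi(x)o)$ bounded. For adjacent $x,x'$, the element $\pi(x)^{-1}\pi(x')$ lies in a fixed finite set.

\smallskip\noindent\textbf{Claim:} \emph{We may assume that $\pi$ takes values in $K_+=\{gt^m\mid g\in E,\ m\ge0\}$.}

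The set $K_+$ is closed under right multiplication by $E$ and by $t$. Right multiplication by $t^{-1}$ moves only the elements of $E$ out of it. So if $x,x'$ are adjacent, with $\pi(x)\in K_+$ and $\pi(x')\notin K_+$, then $x$ is boundedly close to $Eo$. Thus only finitely many edges of $E\backslash O$ leave the set $E\backslash\pi^{-1}(K_+)$.

This set is infinite. Indeed, $\pi(t^mx_0)=t^mf_m$, where $f_m$ lies in a finite subset of $K$. For large $m$ this element lies in $K_+$, and its $t$-exponent tends to infinity. Since $E\backslash O$ is one-ended, all but finitely many $E$-orbits of $O$ are mapped into $K_+$. We redefine $\pi$ on the remaining orbits, equivariantly and with values in $E$. This proves the claim.

\smallskip
Write $\pi(x)=g(x)t^{m(x)}$ with $g(x)\in E$ and $m(x)\ge0$. The function $m$ is bounded on $N$, and it changes by a bounded amount along each edge. For adjacent $x,x'$ we have
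\[
g(x)^{-1}g(x')=t^{m(x)}f\,t^{-m(x)},\qquad f=\pi(x)^{-1}\pi(x')\,t^{m(x)-m(x')}.
\]
Here $f$ ranges over a finite subset of $E_\infty$. Choose $j$ with $t^jft^{-j}\in E$ for all these $f$. Conjugation by $t$ is an endomorphism of $E$, so it multiplies word lengths in $E$ by at most a constant. The pairs with $m(x)<j$ give only finitely many elements $g(x)^{-1}g(x')$. Hence
\[
|g(x)^{-1}g(x')|_E\le c^{\,m(x)+1}
\]
for some constant $c$.

Along a path of length $n$ in $O$ from $y\in N$ to $y'\in N$ we have $m=O(n+1)$. So $|g(y)^{-1}g(y')|_E$ is at most exponential in $n+1$. The group $E$ acts cocompactly on the connected graph $N$, and $g(y)^{-1}y$ ranges over a finite subset of $N$. The proposition follows.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{general}]
Quasiconvex subgroups are undistorted, so assume that $H$ is not quasiconvex. By Lemma~\ref{regular}, $\alpha(\Lambda(H))<\infty$. Proposition~\ref{periodic} and Lemmas~\ref{neck} and \ref{torus} give the required semi-fiber and the group $K$. By Lemma~\ref{lower}, $e^n\preceq\Delta^G_H$.

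For the upper bound, choose for each of the finitely many ends of $\bar C_H$ a pair $(O,N)$ as in Proposition~\ref{retract}, with a common constant $\mu$. Distinct $H$-translates of these sets $O$ are disjoint. Let $Y$ be obtained from $C$ by deleting all the translates of the sets $O-N$. Then $Y$ is $H$-invariant and finite modulo $H$, and it contains the translates of the sets $N$.

Fix $y\in Y$, and let $h\in H$. By (C1), $y$ is joined to $hy$ by a path in $C$ of length $n=O(|h|_G+1)$. Each excursion of this path out of $Y$ lies in a translate of some $O$, and it begins and ends in the corresponding translate of $N$. Using Proposition~\ref{retract} to replace the excursions, we obtain a path in $Y$ of length at most $n\mu^{n+1}$. The same argument shows that $Y$ is connected. So $Y$ is quasi-isometric to $H$, and $\Delta_H^G\preceq e^n$.

Finally, suppose that $\partial G$ has Hausdorff dimension at most $2$. By Theorem~\ref{quoted}(1) it is Ahlfors regular. So the hypothesis holds for every $H$, and $\alpha(\partial G)<\infty$. Since $\Lambda(K)$ has dimension $2$, Theorem~\ref{quoted}(1) also shows that $\sum_{g\in K}e^{-2d(o,go)}$ diverges. By Corollary~\ref{growth}(2), $\Lambda(K)=\partial G$. Hence $K$ acts with finitely many orbits on $C(\partial G)=V$, and it has finite index in $G$.
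\end{proof}

\begin{proof}[Proof of Theorem~\ref{manifold}]
We take $G=\pi_1(M)$ and $X=\HH^n$, and assume that $H$ is not quasiconvex. By Theorem~\ref{general}, the distortion is exponential, and $H$ contains a nontrivial semi-fiber $E$ of a subgroup $K$. By Lemma~\ref{torus} and Theorem~\ref{quoted}(3), $K$ acts cocompactly on a totally geodesic subspace $\Pi\cong\HH^3$. So $N=K\backslash\Pi$ is a closed hyperbolic $3$-manifold with a totally geodesic immersion in $M$.

The Bieri--Neumann--Strebel invariant of a compact $3$-manifold group is symmetric \cite{BNS87}. Thus, if such a group is an ascending HNN extension of a finitely generated group, then the kernel of the associated map to $\Z$ is finitely generated. So $E_\infty$ is finitely generated, and therefore $E_\infty=E$. By Stallings' theorem \cite{Sta62}, $N$ fibers over the circle with fiber group $E$. In particular $\Lambda(E)=\partial\Pi$.

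The manifold $E\backslash\Pi$ is an infinite cyclic cover of a closed manifold, so it has no Green's function. Equivalently, $\sum_{g\in E}e^{-2d(o,go)}=\infty$; see also \cite{Ree81}. Corollary~\ref{growth}(2), applied to the action of $E$ on $\Lambda(H)$, now gives $\Lambda(H)=\partial\Pi$.

So $H$ lies in the stabilizer of $\Pi$ in $G$, which contains $K$ with finite index. Hence $H\cap K$ has finite index in $H$. It contains $E$, and $K/E\cong\Z$. If $H\cap K$ were larger than $E$, then it would have finite index in $K$, and $H$ would be quasiconvex. Therefore $H\cap K=E$, and $E$ has finite index in $H$.
\end{proof}

\begin{rem}\label{sharp}
Theorem~\ref{manifold} fails if one allows Ahlfors $q$-regular sets with $q\le2+\epsilon$, for any $\epsilon>0$. Let $M$ be a closed hyperbolic $4$-manifold with an immersed closed totally geodesic fibered $3$-manifold. Let $K$ be the group of this $3$-manifold and $E$ its fiber group. Choose $g\in\pi_1(M)$ with both fixed points outside $\Lambda(K)$. For large $m$, ping-pong shows that $\langle K,g^m\rangle=K*\langle g^m\rangle$ is quasiconvex, and its critical exponent tends to $2$ as $m\to\infty$. The subgroup $E*\langle g^m\rangle$ is distorted, since it retracts onto $E$. Its limit set lies in the Ahlfors regular set $\Lambda(K*\langle g^m\rangle)$, but it is not a round $2$-sphere.
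\end{rem}

\begin{thebibliography}{BLPS99}

\bibitem[Ago04]{Agol04} I.~Agol, \emph{Tameness of hyperbolic $3$-manifolds}, arXiv:math/0405568.

\bibitem[BLPS99]{BLPS99} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm, \emph{Group-invariant percolation on graphs}, Geom. Funct. Anal. 9 (1999).

\bibitem[BNS87]{BNS87} R.~Bieri, W.~Neumann and R.~Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987).

\bibitem[BJ97]{BJ97} C.~Bishop and P.~Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. 179 (1997).

\bibitem[BK05]{BK05} M.~Bonk and B.~Kleiner, \emph{Conformal dimension and Gromov hyperbolic groups with $2$-sphere boundary}, Geom. Topol. 9 (2005).

\bibitem[Bou00]{Bou00} M.~Bourdon, \emph{Sur les immeubles fuchsiens et leur type de quasi-isom\'etrie}, Ergodic Theory Dynam. Systems 20 (2000).

\bibitem[BMV05]{BMV05} M.~Bourdon, F.~Martin and A.~Valette, \emph{Vanishing and non-vanishing for the first $L^p$-cohomology of groups}, Comment. Math. Helv. 80 (2005).

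\bibitem[BP03]{BP03} M.~Bourdon and H.~Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003).

\bibitem[BM94]{BM94} B.~Bowditch and G.~Mess, \emph{A $4$-dimensional Kleinian group}, Trans. Amer. Math. Soc. 344 (1994).

\bibitem[BDR13]{BDR13} N.~Brady, W.~Dison and T.~Riley, \emph{Hyperbolic hydra}, Groups Geom. Dyn. 7 (2013).

\bibitem[BH99]{BH99} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CG06]{CG06} D.~Calegari and D.~Gabai, \emph{Shrinkwrapping and the taming of hyperbolic $3$-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Can93]{Can93} R.~Canary, \emph{Ends of hyperbolic $3$-manifolds}, J. Amer. Math. Soc. 6 (1993).

\bibitem[Can96]{Can96} R.~Canary, \emph{A covering theorem for hyperbolic $3$-manifolds and its applications}, Topology 35 (1996).

\bibitem[Coo93]{Coo93} M.~Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).

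\bibitem[Gab05]{Gab05} D.~Gaboriau, \emph{Invariant percolation and harmonic Dirichlet functions}, Geom. Funct. Anal. 15 (2005).

\bibitem[Gro93]{Gro93} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[Hou26]{Hou26} Y.~Hou, \emph{Accessible CAT$(-1)$ groups of critical exponent less than one}, arXiv:2609.00557.

\bibitem[Lin25]{Lin25} M.~Linton, \emph{The geometry of subgroups of mapping tori of free groups}, arXiv:2510.03145.

\bibitem[LW26]{LW26} B.~Liu and S.~Wang, \emph{Actions on CAT$(-1)$ spaces with critical exponent less than $1$}, arXiv:2608.18906.

\bibitem[L\"uc02]{Luc02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[MR23]{MR23} C.~Mukherjee and K.~Recke, \emph{Haagerup property and group-invariant percolation}, arXiv:2303.17429.

\bibitem[NS19]{NS19} H.~T.~Nguyen and H.~Sun, \emph{Subgroup distortion of $3$-manifold groups}, arXiv:1904.12253.

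\bibitem[Ree81]{Ree81} M.~Rees, \emph{Checking ergodicity of some geodesic flows with infinite Gibbs measure}, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem[Rip82]{Rip82} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).

\bibitem[Sta62]{Sta62} J.~Stallings, \emph{On fibering certain $3$-manifolds}, in: Topology of $3$-manifolds and related topics, Prentice-Hall, 1962.

\end{thebibliography}

\end{document}
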